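# Zeta elements for elliptic curves at potentially supersingular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over $\mathbb Q$, and $p$ a prime of potentially supersingular reduction that splits in an imaginary quadratic field $L$. We construct the rank two zeta element that Kato's conjectures attach to $E$ over the $\mathbb Z_p^2$-extension of $L$. It is integral, its dual exponentials are the twisted central $L$-values at all characters of finite order, and its localisation at one prime above $p$ is the Greenberg $p$-adic $L$-function. The main new case is additive reduction, where we assume that $p\ge7$ and that $E[p]$ is irreducible. There the reciprocity law comes from Bianchi modular symbols with coefficients in the $p$-adic Langlands correspondence.

## 1. Introduction

Kato's conjectures [K1] predict that the critical $L$-values of a motive along a $p$-adic tower come from a single element in the determinant of Galois cohomology. For an elliptic curve $E/\mathbb Q$ of conductor $N$ over the $\mathbb Z_p^2$-extension $L_\infty$ of an imaginary quadratic field $L$, this element has rank two. Burungale, Skinner, Tian and Wan [BSTW, Thm. 1.14] constructed rank one substitutes when $p\nmid 2N$ splits in $L$ and $E$ is ordinary or has $a_p=0$.

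We construct the rank two element itself at potentially supersingular primes, and we allow $p\mid N$. The curve may then be supercuspidal at $p$, so that the usual reciprocity laws for Beilinson–Flach classes do not apply to it.

Throughout we assume the following.

* **(spl)** The prime $p=v\bar v$ splits in $L$, and $(D_L,N)=1$.
* **(pss)** Either $p\geq3$ is a prime of good supersingular reduction, or $p\geq7$ is a prime of additive, potentially supersingular reduction and $E[p]$ is irreducible.

Put $T=T_pE$, $V=T[1/p]$, $\Gamma=\mathrm{Gal}(L_\infty/L)$ and $\Lambda=\mathbb Z_p[[\Gamma]]$. Let $W=W(\bar{\mathbb F}_p)$ and $\Lambda^{\rm ur}=W[[\Gamma]]$, and let $\Lambda^{\rm cyc}=\Lambda/\mathfrak p_{\rm cyc}$ be the cyclotomic quotient.

### 1.1. Arithmetic of elliptic curves

We begin with two consequences.

**Theorem 1.1.** *If $\chi$ is a finite order character of $\Gamma$ with $L(E/L,\chi,1)\neq0$, then $H^1_f(L,V\otimes\chi)=0$.*

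**Theorem 1.2.** *Suppose that Kato's main conjecture [K2, Conj. 12.10] holds over the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$ for $E$ and its twist $E^L$. Then Kato's main conjecture holds for $E$ over $L_\infty/L$: the element of Theorem 1.3 is a basis of $\mathfrak D$. The two-variable Greenberg main conjecture also holds.*

The hypothesis is known for semistable $E$ with $a_p=0$ [BSTW, Thm. 10.1]. By [FW, Thm. 1.1] it also holds, with $p\mid N$ allowed, if some prime $\ell\not\equiv-1\pmod p$ of non-split multiplicative reduction splits in $L$ and ramifies in $E[p]$.

### 1.2. The zeta element

Let $\Xi:G_L\to\Lambda^\times$ be the inverse of the tautological character. Let $C=R\Gamma(O_L[1/p],T\otimes\Xi)$ be the Selmer complex with unramified conditions away from $p$ and no condition at $p$. Put $\mathfrak D=\det_\Lambda^{-1}C$.

For $w\mid p$ the module $H_w=H^1(L_w,T\otimes\Xi)$ is free of rank two. An element $\mathbf b\in\mathfrak D$ has a localisation in
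$$\textstyle\bigwedge^2(H_v\oplus H_{\bar v})=\bigwedge^2H_v\ \oplus\ (H_v\otimes H_{\bar v})\ \oplus\ \bigwedge^2H_{\bar v}.$$
Write $\mu(\mathbf b)$ for the middle component. Write $\varepsilon(\mathbf b)\in\Lambda^{\rm ur}$ for the image of the last component under the local $\varepsilon$-isomorphism of §2.4.

Fix a Néron differential $\omega_E$, with periods $\Omega^\pm$. For $\chi$ of finite order, specialise $\Xi$ to $\chi$, apply the dual exponential and take the coefficient of $\omega_E$. This gives $e_{w,\chi}:H_w\to\mathbb C_p$. Put $e_\chi=e_{v,\chi}\otimes e_{\bar v,\chi}$. Let $\mathcal L^{\rm Gr}\in\Lambda^{\rm ur}$ be the Greenberg $p$-adic $L$-function of §3.2.

**Theorem 1.3.** *There is a unique $\mathbf z\in\mathfrak D$ such that*
$$e_\chi(\mu(\mathbf z))=\frac{L^{(p)}(E/L,\chi,1)}{\Omega^+\Omega^-}\tag{a}$$
*for every finite order character $\chi$ of $\Gamma$, where $L^{(p)}$ omits the Euler factors above $p$. Moreover:*

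(b) *$\varepsilon(\mathbf z)$ is a unit multiple of $\mathcal L^{\rm Gr}$.*

(c) *Modulo $\mathfrak p_{\rm cyc}$, the element $\mathbf z$ is a unit multiple of the exterior product $z_E\wedge z_{E^L}$ of Beilinson–Kato elements.*

**Remark 1.4.** Contracting $\mathbf z$ with a surjection $y:H_{\bar v}\to\Lambda$ gives an integral class in $H^1(C)$. Its localisation at $\bar v$ is $\mathcal L^{\rm Gr}$ times a generator of $\ker(y)\otimes\Lambda^{\rm ur}$, and its localisation at $v$ is governed by (a). If $p\nmid N$, $a_p=0$ and $y$ is a signed Coleman map, these are, up to units, the two properties in [BSTW, Thm. 1.14].

### 1.3. About the proof

We place $E$ in a family in which newforms of level prime to $p$ are Zariski dense. At those points the Beilinson–Flach classes relate $\mu$ and $\varepsilon$ to $L$-values.

The dual exponential is not continuous in the family, so this relation does not pass directly to $E$. We therefore interpolate Bianchi modular symbols over the family. They give an element of $H_v\otimes H_{\bar v}$ whose dual exponentials can be computed at $E$ as well as at the dense set.

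This yields $\mathbf z$ over the fraction field of $\Lambda$, up to a scalar. We exclude poles by twisting with tame Dirichlet characters and showing that two coordinates of a basis of $\mathfrak D$ become coprime. The Beilinson–Kato elements then determine the scalar.

### 1.4. Related results

The rank two element is predicted in [LZ3, §10]. At good primes, rank one classes for more general newforms appear in [BL], [CLW] and [Xu].

Colmez and Wang [CW] showed over $\mathbb Q$ how to read the symbol $\{0,\infty\}$ as a local Iwasawa cohomology class. Section 4 adapts their idea to $L$. Passing from crystalline points to bad reduction is also the strategy of [FW].

Section 5 uses Taylor–Wiles patching, Nekovář's description of heights as Bockstein maps [Ne, §11], and Eisenbud's 1-generic matrices [Ei].

### 1.5. What remains open

We do not obtain Kato's conjecture for every triple $(E,L,p)$. We do not treat non-split primes, bad primes where $V|_{G_{\mathbb Q_p}}$ is reducible, or additive primes that are Eisenstein or at most $5$. Theorem 1.2 needs the cyclotomic main conjecture as an input, but Theorems 1.1 and 1.3 do not.

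## 2. Notation and preliminaries

Fix $\bar{\mathbb Q}\subset\mathbb C\simeq\mathbb C_p$ inducing $v$. Complex conjugation $\tau$ identifies $G_{L_{\bar v}}$ with $G_{L_v}=G_{\mathbb Q_p}$. Let $N_0$ be the prime-to-$p$ part of $N$, and $\Sigma$ the set of primes dividing $NpD_L$.

In twisted $L$-series a character $\chi$ is evaluated on arithmetic Frobenius elements. We write $\hat\chi$ for its composite with the reciprocity map that sends uniformisers to geometric Frobenius elements. Put $\bar T=E[p]$, and let $\omega$ be the mod $p$ cyclotomic character.

### 2.1. The residual representation

**Lemma 2.1.**

1. *$V|_{G_{\mathbb Q_p}}$ is absolutely irreducible, and neither $1$ nor $\omega$ occurs in $\bar T|_{I_p}$.*
2. *If $p\mid N$, then $\mathrm{End}_{G_{\mathbb Q_p}}(\bar T)=\mathbb F_p$, and $\bar T|_{I_p}^{\rm ss}$ is not a twist of $1\oplus\omega$.*
3. *$\bar T|_{G_{L_\infty}}$ is absolutely irreducible. Some $\sigma\in G_{L^{\rm ab}}$ of pro-order prime to $p$ acts on $T$ as $-1$.*

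*Proof.* A subcharacter of $V|_{G_{\mathbb Q_p}}$ would have integral Frobenius slope, whereas both slopes are $1/2$.

Suppose $p\mid N$. Then $E$ has good reduction over an extension $K/\mathbb Q_p^{\rm ur}$ of degree $e\in\{4,6\}$. Let $h>0$ be the valuation of the coefficient of $X^p$ in the formal multiplication by $p$.

If $h\ge p/(p+1)$, the non-zero $p$-torsion points have valuation $1/(p^2-1)$. As $p+1>e$, inertia stabilises no line.

If $h<p/(p+1)$, one line has points of valuation $(1-h)/(p-1)$, and the other points have valuation $h/(p^2-p)$. Since $0<eh<e<p$, wild inertia acts non-trivially. Thus $\bar T|_{I_p}$ is a non-split extension of $\omega^{1-a}$ by $\omega^a$, with $ea\equiv e-eh\pmod{p-1}$. These two characters are distinct. If $2a\equiv0$ or $2$, then $eh\equiv e$ or $0\pmod{p-1}$, which is impossible. This gives (1) and (2). The global image is irreducible of order divisible by $p$, so the image of $G_{L^{\rm ab}}$ is $\mathrm{SL}_2(\mathbb F_p)$.

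In all other cases, including good reduction, inertia acts by $\theta\oplus\theta^p$ with $\theta^{p-1}\ne1$ and $\theta^{p+1}=\omega$. Then (1) and (2) hold, and $\bar T|_{G_{\mathbb Q_p}}$ is absolutely irreducible. The character $\theta$ is an odd power of a fundamental character, so $\theta^{p-1}$ takes the value $-1$. Hence a commutator of Frobenius with an element of inertia acts as $-1$.

In both cases take for $\sigma$ the prime-to-$p$ part of an element of $G_{L^{\rm ab}}$ acting as $-1$ on $\bar T$. Absolute irreducibility passes from $G_L$ to $G_{L_\infty}$ because $\Gamma$ is pro-$p$. ∎

### 2.2. The family

If $p\nmid N$, put $R=\mathbb Z_p$, $\mathcal T=T$ and $\mathcal X=\{x_E\}$, where $x_E$ is the identity of $R$.

If $p\mid N$, let $\mathbb T$ be the inverse limit of the $\mathbb Z_p$-algebras generated by the diamond operators and the $T_n$, $p\nmid n$, on $\bigoplus_{j\le k}S_j(\Gamma_1(N_0))$. By Katz's density theorem [Go], the newform of $E$ defines a point $x_E$ of $\mathbb T$. Let $R$ be the quotient by a minimal prime contained in $\ker x_E$. It is a complete noetherian local domain and carries a deformation $\mathcal T$ of $T$.

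Let $\mathcal X$ be the set of points $x$ of $R$ given by newforms $f_x\in S_k(\Gamma_0(N_0))$ such that $V_x=\mathcal T_x[1/p]$ is irreducible at $p$ and the Hecke polynomial at $p$ has distinct roots.

**Lemma 2.2.** *The set $\mathcal X$ is Zariski dense in $\operatorname{Spec}R$.*

*Proof.* Eigenforms of level $N_0$ are dense in every component of $\operatorname{Spec}\mathbb T$. The tame character is constant on $R$. Irreducibility at $p$ and tame conductor $N_0$ are open conditions on $\operatorname{Spec}R[1/p]$, and they hold at $x_E$. Finally, by moving along the eigencurve, each eigenform is a $p$-adic limit of eigenforms of level $N_0$ whose two slopes differ. ∎

For $x\in\mathcal X\cup\{x_E\}$, the representation $V_x$ is dual to Deligne's and has Hodge–Tate weights $0$ and $k-1$. Define $e_{w,\chi}$ at $x$ using a basis $\omega_x$ of $\mathrm{Fil}^0D_{\rm dR}(V_x)$. Fix bases $\gamma^\pm$ of $\mathcal T^{\tau=\pm1}$ lifting the cycles that define $\Omega^\pm$.

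Call a function on $\mathcal X$ *elementary* if it has the form $\pm s\,r^{k/2}$, with $s\in W^\times$ and $r\in\mathbb Z_p^\times$ independent of $x$. The character $\det\mathcal T$ interpolates $r^{k-1}$. So, after replacing $\mathcal X$ by a dense subset, any given elementary function comes from a unit of $R\hat\otimes W$.

### 2.3. Tame levels

A *tame level* is a squarefree integer $m$ prime to $\Sigma$, together with a group $\Delta=\prod_{q\mid m}\Delta_q$, subject to two conditions:

* each $q\mid m$ splits in $L(\mu_p)$, and $\mathrm{Frob}_q=-1$ on $\bar T$;
* $\Delta_q$ is a non-trivial $p$-power quotient of $(\mathbb Z/q)^\times$ in which every prime of $\Sigma$ is trivial.

Let $\Xi_m:G_L\to\Lambda[\Delta]^\times$ be the inverse tautological character. A character $\psi$ of $\Delta$ is *primitive* if it has conductor $m$. At primes dividing $m$, all local Galois cohomology vanishes and the Euler factors are units.

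Put $A=R\hat\otimes\Lambda$ and $A^{\rm ur}=R\hat\otimes\Lambda^{\rm ur}$. From now on $H_w=H^1(L_w,\mathcal T\otimes\Xi)$. By Lemma 2.1(1) it is free of rank two over $A$, and the other local cohomology groups vanish. At level $m$ it becomes $H_w[\Delta]$.

The complex $R\Gamma(G_{L,\Sigma m},\mathcal T\otimes\Xi_m)$ is represented by a matrix $\partial:A[\Delta]^{a+2}\to A[\Delta]^a$ in degrees $1,2$. After choosing bases of the $H_w$, localisation is given by two further rows $r_1,r_2$ at $v$ and two rows $\bar r_1,\bar r_2$ at $\bar v$.

Let $\mathbf b_m$ be the standard basis of the inverse determinant. The coordinates of $\mu(\mathbf b_m)$ are the $\det(\partial;r_i;\bar r_j)$, and $\varepsilon(\mathbf b_m)$ is a unit multiple of $\det(\partial;\bar r_1;\bar r_2)$.

The same description applies to $C$ and to its analogue $C_m$ at level $m$. At $x_E$, a basis of $\det^{-1}C_m$ differs from $\mathbf b_m$ by a unit and by non-zero Euler factors at $\Sigma\setminus\{p\}$.

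### 2.4. Regulators

Let $x\in\mathcal X$, and let $\mathcal H$ be the ring of $\mathbb C_p$-analytic functions on the characters of $\Gamma$. Let
$$\mathrm{Reg}_w:H_{w,x}\to\mathcal H\otimes D_{\rm cris}(V_x)$$
be the two-variable regulator of [LZ1].

Let $[\,,\,]$ be the Poincaré pairing, with $\omega_x$ identified with the differential of $f_x$. Fix a root $\alpha$ of the Hecke polynomial, and let $\eta$ be the corresponding Frobenius eigenvector with $[\omega_x,\eta]=1$. If $\chi$ has finite order and conductor exponent $n>0$ at $w$, then
$$[\mathrm{Reg}_w h,\eta](\chi)=g_w(\chi)\,e_{w,\chi}(h),\tag{2.1}$$
where $g_w(\chi)\neq0$ is $\alpha^{-n}$ times a local Gauss sum [LZ1, Thm. 4.15].

**Theorem 2.3** ([N1, Thm. 1.1], [LVZ, §4]). *There is an isomorphism $\varepsilon:\bigwedge^2H_{\bar v}\otimes_AA^{\rm ur}\simeq A^{\rm ur}$ such that at each $x\in\mathcal X$*
$$[\mathrm{Reg}_{\bar v}h,\mathrm{Reg}_{\bar v}h']=\pm\,\ell_k\,[\gamma^+,\gamma^-]\,\varepsilon(h\wedge h').$$
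*Here $\ell_k\ne0$ is the product of Perrin-Riou's $k-1$ logarithmic factors at $\bar v$.*

Nakamura constructs $\varepsilon$ over the family, and [LVZ] constructs an isomorphism at $x$ by this formula. They coincide because both specialise to the de Rham $\varepsilon$-isomorphism at all crystalline twists.

## 3. Beilinson–Kato and Beilinson–Flach elements

### 3.1. Beilinson–Kato elements

For $x\in\mathcal X\cup\{x_E\}$, consider Kato's elements for $f_x$ and $f_x\otimes\chi_L$ attached to $\gamma^+$ and $\gamma^-$ [K2, Thm. 12.5]. Their dual exponentials at a cyclotomic character $\chi$ are $L^{(p)}(f_x,\chi,1)/\Omega_x^+$ and $L^{(p)}(f_x,\chi\chi_L,1)/\Omega_x^-$.

Put $\Omega_x=\Omega_x^+\Omega_x^-$, so that $\Omega_{x_E}=\Omega^+\Omega^-$. By Riemann's bilinear relation,
$$[\gamma^+,\gamma^-]\,\Omega_x\big/\pi^2\langle f_x,f_x\rangle\quad\text{is elementary.}\tag{3.1}$$
Let $\mathcal E\in R\hat\otimes\Lambda^{\rm cyc}$ be the product of the Euler polynomials over $L$ at the primes above $\Sigma\setminus\{p\}$.

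**Theorem 3.1** (Kato, Nakamura). *There is $\mathbf k\in\bigwedge^2H^1(G_{L,\Sigma},\mathcal T\otimes\Lambda^{\rm cyc})[1/p]$ such that*
$$e_\chi(\mu(\mathbf k_x))=\mathcal E_x(\chi)\,L^{(p)}(f_x/L,\chi,1)/\Omega_x$$
*for $x\in\mathcal X\cup\{x_E\}$ and cyclotomic $\chi$ of finite order. At $x_E$ it equals $-\frac12\mathcal E\,z_E\wedge z_{E^L}$.*

For $p\mid N$, apply [N2, Thm. 1.1] over the Hecke algebra to $\mathcal T$ and $\mathcal T\otimes\chi_L$. Its local hypotheses are Lemma 2.1(2). The factor $-\frac12$ arises because $\tau$ acts on the two classes with opposite signs.

By [K2, Thm. 12.4], $\mathbf k_x$ is a multiple of $\mathbf b_{1,x}$ over the fraction field of the cyclotomic Iwasawa algebra. Almost all of the above $L$-values are non-zero, by [Ro] if $k=2$ and by the functional equation otherwise. Hence
$$\mu(\mathbf b_{1,x})\not\equiv0\pmod{\mathfrak p_{\rm cyc}}.\tag{3.2}$$

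### 3.2. The Greenberg $p$-adic $L$-function

Let $\mathbf h$ be the Hida family of tame level $D_L$ with CM by $L$ that passes through $E_1(1,\chi_L)$. Let $\mathfrak c$ be its cuspidal congruence power series [BSTW, §4].

Apply Hida's Rankin–Selberg construction ([H1], [Lo2]), with $\mathbf h$ dominant, to the $p$-adic cusp form $\sum_{(n,pm)=1}T_n[n]^{-1}q^n$ over $R[\Delta]$. Use the normalisation of [Lo1, §2] and multiply by $\mathfrak c$. The result is an element
$$\mathcal L_m\in A^{\rm ur}[\Delta],$$
because $\mathfrak c$ times the projection to $\mathbf h$ is integral on cusp forms. Put $\mathcal L^{\rm Gr}=\mathcal L_{1,x_E}$. For $p\nmid N$ this is the function of [BSTW], up to a unit.

The element $\mathcal L_m$ interpolates Rankin–Selberg values with the Euler factors at $m$ removed. So its image under $\Delta\to1$ is a unit multiple of $\mathcal L_1$. Some interpolated values lie in the range of absolute convergence, so $\mathcal L_{1,x}\neq0$ for $x\in\mathcal X\cup\{x_E\}$.

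### 3.3. Beilinson–Flach elements

Call a finite order character $\chi$ of $\Gamma$ *generic* if its restrictions to inertia at $v$ and $\bar v$ are non-trivial and distinct. Some non-zero element of $\Lambda$ vanishes at all non-generic characters.

**Theorem 3.2** (Loeffler–Zerbes, Loeffler, Burungale–Skinner–Tian–Wan). *There is a unit $u_L\in\Lambda^{\rm ur}$ with the following property. For $x\in\mathcal X$ and $\psi$ primitive of level $m$, there is a class $\mathrm{BF}\in H^1(G_{L,\Sigma m},V_x\otimes\psi\Xi)\otimes\mathrm{Frac}\,\mathcal H$ with*
$$[\mathrm{Reg}_{\bar v}\mathrm{BF},\eta]=0,\qquad[\mathrm{Reg}_{v}\mathrm{BF},\eta]=L_\alpha,\qquad[\mathrm{Reg}_{\bar v}\mathrm{BF},\omega_x]=c\,u_L\ell_k\mathcal L_{m,x,\psi}.$$
*Here $c\in\mathbb C_p^\times$ is elementary if $m=1$. The function $L_\alpha\in\mathcal H$ satisfies, for generic $\chi$,*
$$L_\alpha(\chi)=g_v(\chi)g_{\bar v}(\chi)\frac{i^{k-1}L(f_x/L,\psi\chi,1)}{2^{k+1}\pi^2\langle f_x,f_x\rangle}.$$

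This collects known results for the pair $(f_x\otimes\psi,\mathbf h)$, with the smoothing factor removed and the class rescaled by a constant. The local condition and the two reciprocity laws are [LZ2, Thms. 7.1.2 and 7.1.5]. The interpolation formula is [Lo1, Prop. 2.12 and Thm. 6.3], with $j=k_2=1$. The factor $\ell_k$ compares the regulator of $V_x$ with that of the weight zero twist of its rank one $(\varphi,\Gamma)$-submodule.

The element $u_L$ compares the bases $\omega_{\mathbf h}$ and $\mathfrak c\,\eta_{\mathbf h}$ under $\tau$. It is a unit because the Tate lattice of $\mathbf h$ is induced [BSTW, Thm. 1.21]. For $p=3$ see [BSTW, §6.1].

**Proposition 3.3.** *There is a unit $u\in A^{\rm ur}$ such that, for $x\in\mathcal X$, primitive $\psi$ and generic $\chi$, the following holds at $(x,\psi\chi)$:*
$$\mathcal L_m\cdot e_\chi(\mu(\mathbf b_m))=c_{x,\psi}\,u\,\varepsilon(\mathbf b_m)\,L(f_x/L,\psi\chi,1)/\Omega_x.$$
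*The scalar $c_{x,\psi}$ is non-zero, is independent of $\chi$, and equals $1$ if $m=1$.*

*Proof.* Specialise at $(x,\psi)$. If $H^2$ is not torsion, both sides vanish. Otherwise $H^1\otimes\mathrm{Frac}\,\mathcal H$ has dimension two. On it consider
$$\lambda_1=[\mathrm{Reg}_v,\eta],\qquad\lambda_2=[\mathrm{Reg}_{\bar v},\eta],\qquad\lambda_3=[\mathrm{Reg}_{\bar v},\omega_x].$$
Contract the identity $\lambda_1\wedge\lambda_2\wedge\lambda_3=0$ with $\mathrm{BF}$. Since $\lambda_2(\mathrm{BF})=0$, we get
$$\lambda_1(\mathrm{BF})\,(\lambda_2\wedge\lambda_3)(\mathbf b_m)=-\lambda_3(\mathrm{BF})\,(\lambda_1\wedge\lambda_2)(\mathbf b_m).$$
Substitute Theorems 2.3 and 3.2, and cancel $\ell_k$. Evaluate at $\chi$, use (2.1), and cancel $g_vg_{\bar v}$. By (3.1) the remaining factor for $m=1$ is $u_L^{-1}$ times an elementary function. After shrinking $\mathcal X$, it comes from a unit $u$. ∎

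## 4. Bianchi modular symbols

### 4.1. Local theory

For a profinite $\mathbb Z_p[G_{\mathbb Q_p}]$-module $M$, let $\mathbb D(M)=D(M)^\sharp\boxtimes\mathbb Q_p$ be Colmez's representation of the mirabolic subgroup. Let $y\in\mathbb Q_p^\times$ act through $\mathrm{diag}(y,1)$, and write $\mathbf p$ for the action of $p$.

The functor $\mathbb D$ is exact. The kernel and cokernel of $\mathbf p-1$ are $H^1_{\rm Iw}$ and $H^2_{\rm Iw}$ for $\mathbb Q_p(\mu_{p^\infty})$ ([C1, §§II.5, III.3], [CC]). Put $\mathcal P(M)=\mathbb D(M)_{\mathbb Z_p^\times}$.

**Lemma 4.1.** *On modules whose composition factors occur in $\bar T$, the functor $\mathcal P$ is exact, and there is an exact sequence*
$$0\to H^1(\mathbb Q_p,M)\to\mathcal P(M)\xrightarrow{\ \mathbf p-1\ }\mathcal P(M)\to0.$$

*Proof.* Non-zero $\mathbb Z_p^\times$-invariants in a mod $p$ étale $(\varphi,\Gamma)$-module give an unramified subrepresentation. So $\mathbb D(M)^{\mathbb Z_p^\times}=0$ by Lemma 2.1(1), and $\mathcal P$ is exact.

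Also $H^2(\mathbb Q_p,M)=0$. By Nakayama's lemma the $\mu_{p-1}$-invariant part of $H^2_{\rm Iw}$ vanishes, so $\mathbf p-1$ is surjective on $\mathbb D(M)^{\mu_{p-1}}$. Now take coinvariants. ∎

Apply this to $\mathcal T\otimes\Xi_m$ at $v$ and at $\bar v$. By exactness the modules $\mathcal P$ are topologically free over $A[\Delta]$, so both sequences split. Taking their completed tensor product gives
$$(H_v\otimes H_{\bar v})[\Delta]=\Big(\big(\mathbb D(\mathcal T)\hat\otimes_R\mathbb D(\mathcal T)\hat\otimes\hat\Xi_m\big)_{O_{L,p}^\times}\Big)^{L_p^\times}.\tag{4.1}$$
Twisting $\mathbb D$ by a character involves an unramified period. In (4.1) the two periods cancel, because $\hat\Xi_{m,v}(p)\hat\Xi_{m,\bar v}(p)=1$.

Let $\pi_x$ be the automorphic representation of $f_x$, normalised so that $T_q$ acts by $a_q(f_x)$. We use the $p$-adic Langlands correspondence in the following form.

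**Theorem 4.2.** *There are a topologically free $R$-module $B$ with a continuous action of $\mathrm{GL}_2(\mathbb Q_p)$ and a mirabolic-equivariant map $B\to\mathbb D(\mathcal T)$. The reduction of $B$ is dual to a smooth representation of finite length. For $x\in\mathcal X\cup\{x_E\}$ the following hold.*

1. *$B_x[1/p]\simeq\mathbb D(\mathcal T_x)[1/p]$ is dual to a Banach representation $\Pi_x$, which is topologically irreducible under the mirabolic subgroup.*
2. *$\Pi_x^{\rm alg}=\pi_{x,p}\otimes(\mathrm{Sym}^{k-2})^\vee$. If $x\in\mathcal X$, then $\Pi_x$ is its completion for a finitely generated invariant lattice.*
3. *Embed $\pi_{x,p}$ in $\Pi_x^{\rm alg}$ using the highest weight vector, and suitably scale its Kirillov model. For each finite order character $\chi$ of $G_{\mathbb Q_p}$, the function $\hat\chi1_{\mathbb Z_p^\times}$ then induces the dual exponential on $H^1(\mathbb Q_p,V_x\otimes\chi)\subset\mathcal P(V_x\otimes\chi)$.*

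The family is constructed in [C2, §II.3], [Em, §3.3] and [Pa], whose hypotheses follow from Lemma 2.1(2). Part (1) is in [C1, §III.3] and [C2]. Part (2) is in [BB], [C2, §VI.6] and [Em, Thm. 3.3.22]. Part (3) combines [C2, Prop. VI.3.4] with the reciprocity law of [CC]; see also [CW, §4.3].

**Lemma 4.3.** *Let $x\in\mathcal X\cup\{x_E\}$. An element of $(H_v\otimes H_{\bar v})_x\hat\otimes O_{\mathbb C_p}$ killed by $e_\chi$ for all generic $\chi$ is zero.*

*Proof.* After multiplying by a non-zero element of $\Lambda$, we may assume it is killed for all $\chi$ of finite order. The image $I$ of $O_{L,p}^\times$ in $\Gamma$ is open and isomorphic to $(1+p\mathbb Z_p)^2$. By (4.1), the element is therefore a collection of bounded $\mu_{p-1}^2$-invariant bilinear forms on $\Pi_x$, indexed by $\Gamma/I$.

By Theorem 4.2(3) and Fourier inversion, these forms vanish on pairs of Kirillov functions supported on $\mathbb Z_p^\times$. By invariance under $L_p^\times$, they vanish on all pairs with compact support in $\mathbb Q_p^\times$. Such functions form a mirabolic-stable subspace, which is dense by Theorem 4.2(1). ∎

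### 4.2. A family of symbols

**Proposition 4.4.** *There are elements $\mathbf m_m\in(H_v\otimes H_{\bar v})[\Delta]$ such that, for $x\in\mathcal X\cup\{x_E\}$, primitive $\psi$ and all $\chi$ of finite order,*
$$e_\chi(\mathbf m_{m,x,\psi})=d_{x,\psi}\,L^{(p)}(f_x/L,\psi\chi,1)/\Omega_x.$$
*The scalar $d_{x,\psi}$ is independent of $\chi$ and non-zero at $x_E$. At $x_E$, the image of $\mathbf m_m$ under $\Delta\to1$ is a unit multiple of $\mathbf m_1$.*

*Proof.* Let $\mathbb A^p$ be the finite adeles of $L$ away from $p$. For a $\mathrm{GL}_2(L_p)$-module $Z$ over $R$, let $\mathrm{Symb}(Z)$ consist of the $\mathrm{GL}_2(L)$-equivariant maps
$$\lambda:\mathrm{Div}^0\mathbb P^1(L)\times\mathrm{GL}_2(\mathbb A^p)/U_0(N_0)\longrightarrow Z$$
that are additive in the first variable and have the spherical Hecke eigenvalues of $\mathcal T|_{G_L}$.

*Finiteness.* For an artinian quotient $R'$ of $R$, let $\Pi'$ be the continuous $R'$-dual of $B\otimes R'$. Form the coinvariants of
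$$\mathrm{Div}^0\mathbb P^1(L)\otimes\mathbb Z[\mathrm{GL}_2(\mathbb A^p)/U_0(N_0)]\otimes\Pi'\otimes_{R'}\Pi'$$
under $\mathrm{GL}_2(L)$ and the Hecke ideal. They commute with base change.

They are also finitely generated. Indeed, $\Pi'$ is a finitely generated smooth representation, class numbers are finite, and $\mathrm{Div}^0\mathbb P^1(L)$ is finitely generated over every arithmetic subgroup. Their inverse limit is thus a finite $R$-module $\mathcal N$, with
$$\mathrm{Hom}_R(\mathcal N,R)=\mathrm{Symb}(B\hat\otimes_RB),$$
and similarly at each point $x$.

*Fibres.* The base change of $\pi_x$ is cuspidal by Lemma 2.1(3), and has tame conductor $N_0O_L$. The Eichler–Shimura–Harder isomorphism [Ha] and multiplicity one show that $\mathrm{Symb}((\Pi_x^{\rm alg}\otimes\Pi_x^{\rm alg})^*)$ is a line. As $\Pi_x^{\rm alg}$ is dense in $\Pi_x$, the fibre of $\mathcal N$ at each $x\in\mathcal X\cup\{x_E\}$ has dimension at most one.

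For $x\in\mathcal X$, the classical symbol is bounded on finitely generated lattices, by the same finiteness argument. It therefore extends to $\Pi_x\times\Pi_x$ by Theorem 4.2(2).

So the support of $\mathcal N$ contains $\mathcal X$, and is all of $\operatorname{Spec}R$. Since $R$ is a domain, $\mathcal N$ is free of rank one near $x_E$. Choose $\lambda\in\mathrm{Symb}(B\hat\otimes_RB)$ with $\lambda_{x_E}\neq0$.

*Evaluation.* Let $\delta$ be an idele generating the different, trivial at unramified primes. Let $n_m$ have component $\left(\begin{smallmatrix}1&1/q\\0&1\end{smallmatrix}\right)$ at each prime above $q\mid m$, and component $1$ elsewhere. Put
$$\mathbf m_m=\sum_y\lambda\big((0)-(\infty),\ \mathrm{diag}(y\delta^{-1},1)\,n_m\big)\otimes\hat\Xi_m(y)^{-1},$$
where $y\in(\mathbb A^p)^\times$ runs over representatives of the ray class group modulo $m$.

Multiplying $y$ by $\beta\in L^\times$ changes a summand by the action of $\beta\in L_p^\times$. Hence the sum is well defined in the coinvariants in (4.1), and is invariant under $L^\times$. By density it is invariant under $L_p^\times$, so it lies in $(H_v\otimes H_{\bar v})[\Delta]$.

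The restriction of $\lambda_x$ to locally algebraic vectors is a multiple of the classical symbol, and the multiple is non-zero at $x_E$. By Theorem 4.2(3), $e_\chi(\mathbf m_{m,x,\psi})$ is therefore a constant times Hecke's integral for the value at $s=1$ [H2].

The local integrals equal $1$ above $p$, and the Euler factors away from $pm$. At $\mathfrak q\mid m$ they are non-zero Gauss sums depending only on $\psi$. This proves the formula.

For trivial $\psi$, the integral at $\mathfrak q\mid m$ is instead $L_{\mathfrak q}\cdot(q-1-qL_{\mathfrak q}^{-1})$, where $L_{\mathfrak q}$ is the local $L$-value. The second factor is interpolated by an element of $\Lambda$ congruent to $-4$. The last assertion follows from Lemma 4.3. ∎

### 4.3. Passage to $E$

Propositions 3.3 and 4.4 and Lemma 4.3 give, for $x\in\mathcal X$ and primitive $\psi$,
$$d_{x,\psi}\,\mathcal L_m\,\mu(\mathbf b_m)=c_{x,\psi}\,u\,\varepsilon(\mathbf b_m)\,\mathbf m_m\qquad\text{at }(x,\psi).\tag{4.2}$$

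Call two vectors of power series *proportional* if all $2\times2$ minors of their coefficient sequences vanish. This is a Zariski closed condition on $x$, so Lemma 2.2 gives the following.

**Corollary 4.5.** *For primitive $\psi$, the vectors $\mathcal L_m\,\mu(\mathbf b_m)$ and $u\,\varepsilon(\mathbf b_m)\,\mathbf m_m$ are proportional at $(x_E,\psi)$.*

Both vectors are linear in $\mathbf b_m$. The corollary therefore also holds for a basis of $\det^{-1}C_m$.

## 5. Integrality

In this section everything is specialised at $x_E$. The matrix $\partial$ and the rows $r_i,\bar r_i$ now represent $C$, and $\mathbf b$ is the resulting basis of $\mathfrak D$. Put
$$F=\det(\partial;\bar r_1;\bar r_2),\qquad F'=\det(\partial;r_1;\bar r_1).$$
Since $C_m\otimes_{\Lambda[\Delta]}\Lambda\simeq C$, we can represent $C_m$ by matrices lifting those of $C$. They define lifts $F_m$ and $F_m'$.

**Proposition 5.1.** *The element $F$ divides $\mathcal L^{\rm Gr}$ in $\Lambda^{\rm ur}$. In particular $F\ne0$.*

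Fix a height one prime $\mathfrak p\neq\mathfrak p_{\rm cyc}$ of $\Lambda$. Put $\bar\Lambda=\Lambda/\mathfrak p$, with fraction field $\kappa$.

### 5.1. Commutator pairings

Put $\mathbb V=T\otimes\mathrm{Ind}_L^{\mathbb Q}\Xi\otimes\kappa$. It is absolutely irreducible, by Lemma 2.1(3) and because $\Xi\not\equiv\Xi^\tau\pmod{\mathfrak p}$. Let
$$\mathcal A=H^1(G_{\mathbb Q,\Sigma},\mathbb V),\qquad\mathcal B=H^1(G_{\mathbb Q,\Sigma},\mathbb V^*(1)),$$
meaning the cohomology of the natural $\bar\Lambda$-lattices tensored with $\kappa$.

Let $\mathbb G\subset G_{L_\infty}$ be the kernel of the action on $T$. The element $\sigma$ is central in $G_{\mathbb Q}/\mathbb G$ and acts as $-1$. So restriction to $\mathbb G$ is injective on $\mathcal A$ and $\mathcal B$. For $g,h\in\mathbb G$ define a bilinear form on $\mathcal A\times\mathcal B$ by
$$\delta_{g,h}(a,b)=\langle a(g),b(h)\rangle-\langle a(h),b(g)\rangle.$$

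**Lemma 5.2.**

1. *Over any extension of $\kappa$, if $a\ne0$ and $b\ne0$, then $\delta_{g,h}(a,b)\ne0$ for some $g,h$.*
2. *Let $t\in\mathbb Z_p[\Gamma]$ be invariant under $\tau$ and inversion. For each $g\in\mathbb G$ there is $g'\in\mathbb G$ with $\delta_{g',h}=t\,\delta_{g,h}$ for all $h$.*

*Proof.* (1) The span of the vectors $(a(g),b(g))$ in $\mathbb V\oplus\mathbb V^*(1)$ is Galois stable. By irreducibility it surjects onto both factors.

Suppose all $\delta_{g,h}(a,b)$ vanish. Then this span is isotropic for the standard symplectic form. It is therefore the graph of an invariant non-degenerate symmetric pairing $\mathbb V\times\mathbb V\to\kappa(1)$.

Restriction to $G_{L_\infty}$ shows that this pairing is the Weil pairing tensored with an invariant form on $\mathrm{Ind}\,\Xi$. That form must be alternating, so $\det\mathrm{Ind}\,\Xi=1$. But $\tau$ has determinant $-1$.

(2) By Lemma 2.1(3), $\mathbb Z_p[G_{L_\infty}]$ surjects onto $\mathrm{End}(T)$. So for each $\gamma\in\Gamma$, some element of $\mathbb Z_p[G_L]$ acts as $1\otimes\xi(\gamma)$ on $T\otimes\xi$ for every character $\xi$ of $\Gamma$.

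By the invariance of $t$, some element of $\mathbb Z_p[G_L]$ then acts as $t$ on both $\mathbb V$ and $\mathbb V^*(1)$. Apply it to the image of $g$ in the maximal abelian pro-$p$ quotient of $\mathbb G$. ∎

### 5.2. Patching

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, and put $W'=\varprojlim_j\prod_{\mathcal U}W/p^j$. This is a complete discrete valuation ring with uniformiser $p$.

Let $\mathfrak p'$ be a height one prime of $W'[[\Gamma]]$ above $\mathfrak p$, with residue field $\kappa'$. Let $k_0\subset\kappa'$ be the fraction field of the image of $W'$.

The ring $W'[[\Gamma]]/\mathfrak p'$ has dimension two, so some $\gamma\in\Gamma$ is transcendental over $k_0$. The same is then true of some elementary symmetric function $t$ of $\gamma^{\pm1},\gamma^{\pm\tau}$.

Choose pairs $(g_i,h_i)$, $1\le i\le s$, whose forms span the space of all $\delta_{g,h}$. Using Lemma 5.2(2), choose $s$ further pairs whose forms are $t$ times these. Put $r=2s$ and $\sigma_i=\sigma[g_i,h_i]$.

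Each $\sigma_i$ fixes $L(\mu_{p^\infty},\ell^{1/p^\infty}:\ell\in\Sigma)$ and acts as $-1$ on $T$. By Chebotarev's theorem there are tame levels $m_n=q_{1,n}\cdots q_{r,n}$ with $\Delta_{q_{i,n}}\simeq\mathbb Z/p^n$ and $\mathrm{Frob}_{q_{i,n}}\to\sigma_i$ in $G_{\mathbb Q,\Sigma}$.

Let $1+X_i$ be the generator of $\Delta_{q_{i,n}}$ determined, through tame inertia, by a fixed basis of $\mathbb Z_p(1)$. Taking coefficientwise limits along $\mathcal U$ gives a ring homomorphism
$$\prod_n\Lambda^{\rm ur}[\Delta_n]\longrightarrow\mathcal R=W'[[\Gamma]][[X_1,\dots,X_r]].$$
We denote limits by the subscript $\infty$.

For a subset $J$ of the four local rows, the matrix $(\partial;J)$ represents the Selmer complex with local condition $\ker J$ at $p$. Over $\kappa$ its kernel is a subspace $\mathcal A_J\subset\mathcal A$. By Poitou–Tate duality [Ne, §6.3], its cokernel is dual to a subspace $\mathcal B_J\subset\mathcal B$. Here we use that, away from $p$, the unramified conditions are orthogonal complements if $\kappa$ has characteristic zero, and the local complexes are acyclic if $\mathfrak p=(p)$.

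**Lemma 5.3.** *The coefficient of $X_i$ in $(\partial;J)_\infty$ induces the form $\pm\delta_{g_i,h_i}$ on $\mathcal A_J\times\mathcal B_J$, with a sign independent of $i$.*

*Proof.* After scaling, take cocycles $a,b$ over $\bar\Lambda$ satisfying the local conditions. As $\sigma-1$ is invertible, we may assume $a(\sigma)=b(\sigma)=0$. Then $a(\sigma_j)=b(\sigma_j)=0$ for all $j$.

The class $a\cup b\in H^2(G_{\mathbb Q,\Sigma},\bar\Lambda(1))$ is locally trivial, hence zero. Write $a\cup b=d\nu$, so that
$$\nu(gh)=\nu(g)+g\nu(h)-\langle a(g),g\,b(h)\rangle.$$
On the closed subgroup generated by $\sigma$, the cochain $\nu$ is a homomorphism to a pro-$p$ group. So $\nu(\sigma)=0$, and the displayed relation gives
$$\nu(\sigma_i)=\nu([g_i,h_i])=-\delta_{g_i,h_i}(a,b).$$

Now work in a fixed finite quotient of $\bar\Lambda$, with $n$ large. The coefficient of $X_i$ at level $m_n$ induces a Bockstein map. Up to sign, it is cup product with $\chi_i:G_{\mathbb Q}\to\Delta_{q_{i,n}}=\mathbb Z/p^n$. By the definition of the global duality pairing,
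$$\langle\chi_i\cup a,b\rangle=\pm\sum_{\ell\in\Sigma\ \text{or}\ \ell\mid m_n}\mathrm{inv}_\ell\big(\chi_i\cup(\nu-\nu_\ell)\big),$$
where $\nu_\ell$ is the trivialisation of $a\cup b$ given by the local conditions.

At $\ell\in\Sigma$ the character $\chi_i$ is trivial. At $q_{j,n}$ the cocycles $a,b$ vanish on the decomposition group, so $\nu_\ell=0$ and $\nu$ is an unramified homomorphism. The term is therefore zero for $j\neq i$. For $j=i$ it is $\pm\nu(\mathrm{Frob}_{q_{i,n}})=\pm\nu(\sigma_i)$. Pass to the limit. ∎

Let $\mathcal O$ be the localisation of $\mathcal R$ at $(\mathfrak p',X_1,\dots,X_r)$. It is regular of dimension $r+1$, hence factorial.

**Lemma 5.4.** *In $\mathcal O$, the element $F_\infty$ is non-zero. It is coprime to $F'_\infty$ and to every non-zero element of $W'[[X_1,\dots,X_r]]$.*

*Proof.* The ring $\mathcal O/\mathfrak p'$ has associated graded ring $\kappa'[X]$. Over it, $(\partial;J)_\infty$ is equivalent to the sum of an identity matrix and a matrix with no constant term. By Lemma 5.3, the linear part of the latter is
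$$\beta_J(X)=\pm\sum_iX_i\,\delta_{g_i,h_i}\big|_{\mathcal A_J\times\mathcal B_J}.$$

Let $n_1\geq n_2$ be the dimensions of these two spaces. By Lemma 5.2(1), asking a given non-zero vector of the smaller space to lie in the kernel of $\beta_J(X)$ imposes $n_1$ independent linear conditions on $X$. Hence $\beta_J$ drops rank in codimension at least $n_1-n_2+1$.

Taking $J=\{\bar r_1,\bar r_2\}$, we see that $F_\infty\bmod\mathfrak p'$ is non-zero, with initial form a scalar multiple of $\det\beta_J$.

Taking $J=\{\bar r_1\}$ or $J=\{r_1,\bar r_1,\bar r_2\}$, we have $n_1-n_2=1$. The maximal minors of $(\partial;J)_\infty$ then cut out a locus of dimension at most $r-2$ modulo $\mathfrak p'$. So their locus has codimension at least two in $\operatorname{Spec}\mathcal O$.

Suppose $F_\infty$ and $F'_\infty$ both vanish at a point. Then either $(\partial;\bar r_1)_\infty$ is not surjective there, or its kernel is a line killed by both $\bar r_2$ and $r_1$. Either way the point lies in one of the two loci above. This proves the first coprimality.

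An irreducible $h\in W'[[X]]$ remains prime in $\mathcal R$. Suppose it is a non-unit of $\mathcal O$ dividing $F_\infty$. Then the initial form of $h\bmod\mathfrak p'$ is a factor of $\det\beta_J$, of degree $e>0$, with coefficients in $k_0$.

Write $X=(X',X'')$ in two blocks of length $s$. The polynomial $\det\beta_J$ depends only on $X'+tX''$, so this factor has the form $h_0(X'+tX'')$. Setting $X''=0$ shows that $h_0$ has coefficients in $k_0$. Setting $X'=0$ then gives $t^e\in k_0$, a contradiction. ∎

### 5.3. Proof of Proposition 5.1

We have $\mathbf m_1\ne0$ by Proposition 4.4 and [Ro]. Order the local bases so that its $(1,1)$-coordinate is non-zero. Let $Z_m$ be the $(1,1)$-coordinate of $u\,\mathbf m_m$, multiplied by the unit relating $\varepsilon$ to $F_m$.

By Corollary 4.5, $\mathcal L_mF'_m$ and $Z_mF_m$ are proportional at each primitive $\psi$. Expand them as power series on $\Gamma$ with coefficients in $W[\Delta]$. The $2\times2$ minors of their coefficients are killed by $X_1\cdots X_r$, which vanishes at all imprimitive $\psi$. These minors therefore vanish in the domain $W'[[X]]$.

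Now $Z_\infty\neq0$ by the last assertion of Proposition 4.4, and $F_\infty\ne0$. Hence
$$c_1\,\mathcal L_\infty F'_\infty=c_2\,Z_\infty F_\infty,\qquad c_1,c_2\in W'[[X]],\quad c_1\ne0.$$
By Lemma 5.4, $F_\infty$ divides $\mathcal L_\infty$ in $\mathcal O$. Setting $X=0$ shows that $F$ divides $\mathcal L^{\rm Gr}$ locally at $\mathfrak p'$. In particular $F\neq0$.

It remains to treat $\mathfrak p_{\rm cyc}$. Since $F\,\mathbf m_1\neq0$, Corollary 4.5 for $m=1$ shows that $F$ divides every coordinate of $\mathcal L^{\rm Gr}\mu(\mathbf b)$ in $\Lambda^{\rm ur}[1/p]$. By (3.2), one coordinate of $\mu(\mathbf b)$ is a unit at $\mathfrak p_{\rm cyc}$.

Thus $F\mid\mathcal L^{\rm Gr}$ in $W'[[\Gamma]]$, and hence in $\Lambda^{\rm ur}$ by faithful flatness. ∎

## 6. Proofs of the main results

### 6.1. Proof of Theorem 1.3

Write $d_x$ for the scalar of Proposition 4.4 at level $m=1$.

*The cyclotomic line.* Let $x\in\mathcal X\cup\{x_E\}$. We claim that $\mathbf m_{1,x}$ is a multiple of $\mu(\mathbf b_{1,x})$ over the fraction field. This is clear if $d_x=0$, since then $\mathbf m_{1,x}=0$. Otherwise it follows from (4.2) if $x\in\mathcal X$, and from Corollary 4.5 and Proposition 5.1 if $x=x_E$. In both cases we use that $\mathcal L_{1,x}\,\mu(\mathbf b_{1,x})\neq0$.

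By (3.2) the multiplier is regular at $\mathfrak p_{\rm cyc}$. So $\mathbf m_{1,x}^{\rm cyc}$ and $\mu(\mathbf k_x)$ are both multiples of $\mu(\mathbf b_{1,x})^{\rm cyc}$. Compare their dual exponentials at the infinitely many cyclotomic characters with non-zero $L$-value. This gives
$$d_x\,\mu(\mathbf k_x)=\mathcal E_x\,\mathbf m_{1,x}^{\rm cyc}.\tag{6.1}$$
In particular $d_{x_E}\in\mathbb Q_p^\times$.

*The scalar.* By (4.2) and (6.1), the two concatenated vectors
$$\big(\mathcal L_1\,\mu(\mathbf b_1),\ \mu(\mathbf k)\big)\qquad\text{and}\qquad\big(u\,\varepsilon(\mathbf b_1)\,\mathbf m_1,\ \mathcal E\,\mathbf m_1^{\rm cyc}\big)$$
are proportional at every $x\in\mathcal X$. Hence they are proportional at $x_E$. There $\mu(\mathbf k)\neq0$, so (6.1) identifies their ratio as $d_{x_E}$. Replacing $\mathbf b_{1,x_E}$ by the basis $\mathbf b$ of $\mathfrak D$, we obtain
$$d_{x_E}\,\mathcal L^{\rm Gr}\,\mu(\mathbf b)=u\,\varepsilon(\mathbf b)\,\mathbf m_{1,x_E}.\tag{6.2}$$

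*The element.* Define
$$\mathbf z=d\,\mathbf b,\qquad d=\frac{\mathcal L^{\rm Gr}}{u\,\varepsilon(\mathbf b)}.$$
Proposition 5.1 gives $d\in\Lambda^{\rm ur}$. By (6.2) we have $\mu(\mathbf z)=d_{x_E}^{-1}\mathbf m_{1,x_E}$, so $d\in\mathrm{Frac}\,\Lambda$. Therefore $d\in\Lambda$ and $\mathbf z\in\mathfrak D$.

Property (a) is now Proposition 4.4, and (b) holds by definition. Property (c) follows from (6.1), (3.2) and Theorem 3.1. Uniqueness follows from Lemma 4.3, since $\mu(\mathbf b)\neq0$. ∎

### 6.2. Proof of Theorem 1.1

The Euler factors above $p$ are non-zero at $s=1$. So (a) gives $\det(\partial;e_{v,\chi};e_{\bar v,\chi})\ne0$ at $\chi$. Thus no non-zero class in $H^1(C\otimes\chi)[1/p]$ is killed by both dual exponentials. Every class in $H^1_f(L,V\otimes\chi)$ lies in this space and is killed by both. ∎

### 6.3. Proof of Theorem 1.2

The complex $C\otimes\Lambda^{\rm cyc}$ is the direct sum of the corresponding complexes for $E$ and $E^L$ over $\mathbb Q$. The hypothesis implies that $z_E\wedge z_{E^L}$ is a basis of its inverse determinant. By (c), $d$ is a unit modulo $\mathfrak p_{\rm cyc}$, hence a unit of $\Lambda$. So $\mathbf z$ is a basis of $\mathfrak D$.

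By (b) we then have $(F)=(\mathcal L^{\rm Gr})$. By Poitou–Tate duality, $F$ generates the characteristic ideal of the Pontryagin dual of the Selmer group that is strict at $v$ and relaxed at $\bar v$. This is the Greenberg main conjecture. ∎
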